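\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Rspace}{\mathbf{R}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\conv}{conv}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Helly numbers grow linearly with Betti numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  Let $\F$ be a finite family of subsets of $\R^d$, and suppose that the
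  first $\lceil d/2\rceil$ reduced $\Z_2$-Betti numbers of the
  intersection of each proper subfamily are at most $b$. Goaoc, Pat\'ak,
  Pat\'akov\'a, Tancer and Wagner proved a tower-type bound, in terms of
  $b$ and $d$, on the Helly number of $\F$. We prove that this Helly
  number is less than $\frac43(d+3)^3(b+1)$. The linear dependence on $b$
  is optimal. We obtain the analogous bound for Radon numbers, and we show
  that Helly numbers stay bounded when the Betti numbers grow sublinearly
  in the number of sets intersected, which is again optimal.

  The proof replaces Ramsey's theorem by a dimension count, carried out in
  an explicit chain complex spanned by words.
\end{abstract}

\section{Introduction}

By Helly's theorem, whenever finitely many convex sets in $\R^d$ have no
common point, some $d+1$ or fewer of them already have none. The
\emph{Helly number} measures the same phenomenon for an arbitrary finite
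family $\F$. It is the maximum size of an inclusion-minimal subfamily of
$\F$ with empty intersection, and is taken to be $1$ if there is no such
subfamily.

Convexity can be traded for topological assumptions. A very general result
of this kind is due to Goaoc, Pat\'ak, Pat\'akov\'a, Tancer and
Wagner~\cite{GPPTW}: the Helly number of a family in $\R^d$ is bounded as
soon as the low-dimensional Betti numbers of its intersections are. Their
proof iterates the hypergraph Ramsey theorem, and the resulting bound is
enormous, whereas the known examples have Helly numbers linear in the Betti
numbers. We show that the examples have the right order of growth.

\subsection{Problem statement and results}

Homology is singular and has coefficients in $\Z_2$, and $\tilde\beta_i$
stands for the $i$th reduced Betti number. Let $h(b,d)$ be the largest
Helly number of a finite family $\F$ of subsets of $\R^d$ that satisfies
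\begin{equation}\label{e:hyp}
  \tilde\beta_i\Bigl(\bigcap\G\Bigr)\le b
  \qquad\text{for all }\G\subsetneq\F\text{ and }0\le i\le\lceil d/2\rceil-1 .
\end{equation}
The main theorem of~\cite{GPPTW} says that $h(b,d)$ is finite. Put
\[
  C_d=4\bigl(1^2+2^2+\dots+(d+2)^2\bigr)=\tfrac23(d+2)(d+3)(2d+5)<\tfrac43(d+3)^3 .
\]

\begin{theorem}\label{t:main}
  For all integers $b\ge0$ and $d\ge1$ we have $h(b,d)\le C_d\,(b+1)$.
\end{theorem}

As in~\cite{GPPTW}, the sets are arbitrary, and nothing is assumed about
homology in dimension $\lceil d/2\rceil$ or above. The following
construction is essentially~\cite[Example~2]{GPPTW}.

\begin{example}\label{ex:lower}
  Let $d\ge2$ and $k=\lceil d/2\rceil\le d-1$. The $k$-skeleton of a
  simplex with $d+2$ vertices embeds linearly in $\R^d$: use the vertices
  of a $d$-simplex and its barycenter. Let $\Gamma\subseteq\R^d$ consist of
  $b+1$ disjoint copies of it. For each vertex $v$, let $U_v$ be the union
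  of the simplices of $\Gamma$ that avoid $v$. The sets $U_v$ have no
  common point. A nonempty proper subfamily intersects in a nonempty
  disjoint union of at most $b+1$ $k$-skeleta of simplices, so
  \eqref{e:hyp} holds and the Helly number is $(d+2)(b+1)$.
\end{example}

For all $d\ge2$ and $b\ge 0$ we therefore have
\[
  (d+2)(b+1)\ \le\ h(b,d)\ <\ \tfrac43(d+3)^3(b+1).
\]
This determines the order of $h(b,d)$ in every fixed dimension. The
dependence on $d$ is now known to be polynomial, but we do not determine
its exponent. In particular, we do not know whether
$h(b,d)=O\bigl(d(b+1)\bigr)$.

\subsection{Relation to previous work}

Earlier bounds come from two methods; see the survey~\cite{PP}.

\begin{itemize}
\item \emph{Non-embeddability.} Matou\v sek~\cite{Mat} combined the Van
  Kampen--Flores theorem with Ramsey's theorem to treat intersections with
  boundedly many, sufficiently connected, components. Goaoc et
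  al.~\cite{GPPTW} moved the argument to chain maps, and
  Pat\'akov\'a~\cite{Patakova} extended their result to Radon numbers. All
  these bounds are of tower type. Pat\'ak~\cite{Patak} obtained the bound
  $O(b^{2d+3})$, and $O(b^6)$ in the plane, under the additional assumption
  that $\tilde\beta_1,\dots,\tilde\beta_{\lceil d/2\rceil-1}$ vanish for
  all intersections. He points out that allowing these Betti numbers to be
  nonzero meets substantial obstacles, and by~\cite{PP} it was not known
  whether his technique can be combined with that of~\cite{GPPTW}.
  Theorem~\ref{t:main} needs no vanishing assumption, and it also improves
  Pat\'ak's bounds to linear ones.

\item \emph{Nerves.} Bounds linear in the number of components were proved
  by Amenta~\cite{Amenta}, Kalai and Meshulam~\cite{KM}, and Colin de
  Verdi\`ere, Ginot and Goaoc~\cite{CGG}. Their factor $d+1$ is better than
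  $C_d$. However, they require well-behaved (for instance open) sets, and
  the components of the intersections must be acyclic, up to a slack for
  small subfamilies in~\cite{CGG}.
\end{itemize}

We follow the first method. From~\cite{GPPTW} we take the homological Van
Kampen--Flores theorem and the idea of a constrained chain map, and
from~\cite{Patakova} the observation that such maps also bound Radon
numbers. Our contribution is a new way to construct these maps.

Two ideas from other areas guided the construction. The numbers $\omega_j$
in Proposition~\ref{p:test} are the Herzog--K\"uhl ratios~\cite{HK} of a
pure free resolution, and our chain complex was designed as an elementary
substitute, over $\Z_2$, for the pure resolutions of~\cite{EFW,ES}. The
choice of multiples of squares to keep these ratios small is the one behind
\v Spalek's dual polynomial for the OR function~\cite{Spalek}. No result of
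these four papers is needed below.

\subsection{Further consequences}

\paragraph{Growing Betti numbers.}
Because the bound is linear, the Betti numbers need not be bounded
uniformly.

\begin{corollary}\label{c:growth}
  Let $b\ge0$, and let $\F$ be a finite family of subsets of $\R^d$ such
  that
  \[
    \tilde\beta_i\Bigl(\bigcap\G\Bigr)\le b+\frac{|\G|}{2C_d}
    \qquad\text{for all }\G\subsetneq\F\text{ and }0\le i\le\lceil d/2\rceil-1 .
  \]
  Then the Helly number of $\F$ is at most $2C_d(b+1)$.
\end{corollary}

\begin{proof}
  Consider an inclusion-minimal subfamily with empty intersection, of size
  $N$. It satisfies~\eqref{e:hyp} with $\lfloor b+N/(2C_d)\rfloor$ in place
  of $b$. By Theorem~\ref{t:main}, $N\le C_d(b+1)+N/2$.
\end{proof}

In particular, if these Betti numbers are at most $\psi(|\G|)$ for a
function $\psi(t)=o(t)$, then the Helly number is bounded in terms of
$\psi$ and $d$. This fails for $\psi(t)=t$, as noted
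in~\cite[Example~4]{GPPTW}: the $N$ sets $[0,N)\setminus[i-1,i)$, for
$i=1,\dots,N$, have Helly number $N$.

\paragraph{Radon numbers and other spaces.}
Let $\F$ be a family of subsets of a topological space $\Rspace$. The hull
$\conv_\F S$ of $S\subseteq\Rspace$ is the intersection of all members of
$\F$ containing $S$, or $\Rspace$ if there is none. The \emph{Radon number}
of $\F$ is the least $r$ such that any $r$ points of $\Rspace$ contain two
disjoint nonempty subsets with intersecting hulls. The next theorem is a
linear version of the main result of~\cite{Patakova}. Homological
almost-embeddings are recalled in Section~\ref{s:hae}.

\begin{theorem}\label{t:radon}
  Let $K$ be a simplicial complex with $c\ge2$ vertices that has no
  homological almost-embedding in $\Rspace$. Let $b\ge 0$ be an integer,
  and suppose that $\tilde\beta_i(\conv_\F S)\le b$ for all finite nonempty
  $S\subseteq\Rspace$ and all $0\le i<\dim K$. Then the Radon number of
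  $\F$ is at most
  \[
    n(b,c):=1+4(b+1)\bigl(1^2+2^2+\dots+(c-1)^2\bigr).
  \]
  In particular, if $\Rspace=\R^d$ and the assumption on the hulls holds
  for $0\le i\le\lceil d/2\rceil-1$, then the Radon number is at most
  $C_d(b+1)+1$.
\end{theorem}

By a theorem of Avvakumov, Bin and Goaoc~\cite{ABG}, a suitable $K$ of
dimension $\lceil d/2\rceil$ exists whenever $\Rspace$ is a compact
$(\lceil d/2\rceil-1)$-connected PL manifold of dimension $d\ge3$. So Radon
numbers are $O(b+1)$ on each such manifold as well.

\subsection{Proof outline}

Suppose that $U_1,\dots,U_n$ is a minimal family with empty intersection,
and let $X_I=\bigcap_{i\notin I}U_i$. Disjoint index sets $I$ give disjoint
sets $X_I$. Let $K$ be a non-embeddable complex with $c$ vertices. To reach
a contradiction, we want to partition the indices into blocks
$A_1,\dots,A_c$ and to map each face $\sigma$ of $K$ to a chain in $X_I$,
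where $I$ is the union of the blocks indexed by $\sigma$.

Here is how linear algebra finds such a map when $K$ is a single edge. Pick
points $p_i\in X_{\{i\}}$ and consider a $0$-chain $z=\sum_i\varphi_ip_i$
with unknown coefficients in $\Z_2$. One linear condition makes the number
of points of $z$ even, and at most $b$ more make $z$ a boundary in
$X_{\{1,\dots,n\}}$. If $n>b+1$, there is a solution with some
$\varphi_i=1$. Then $p_i$ and $z+p_i$ serve as the images of the two
vertices, with $A_1=\{i\}$. The partition is chosen only after the linear
system has been solved.

In general we fix block sizes $m_1<\dots<m_c$ and introduce one unknown for
\emph{every} partition with these sizes. Asking that a cycle be a boundary
costs at most $b$ linear conditions. Doing this separately for each
partition and each face would give far more conditions than unknowns.
However, the cycles belonging to different partitions can be assembled from
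a much smaller common supply. This supply is encoded in a chain complex $Q$
that depends only on $m_1,\dots,m_c$. For the sizes $1,L,4L,9L,\dots$ with
$L=4(b+1)$, the conditions become fewer than the unknowns.

Section~\ref{s:hae} reduces our theorems to the existence of constrained
chain maps. Section~\ref{s:count} states the properties of $Q$ and performs
the dimension count. Section~\ref{s:words} constructs $Q$.

\subsection{Notation}

We write $[n]=\{1,\dots,n\}$, and $\Delta_n^{(k)}$ for the $k$-skeleton of
the $n$-dimensional simplex. All vector spaces are over $\Z_2$. We use
$C_*(K)$ for the simplicial chains of a finite complex $K$ and $C_*(X)$ for
the singular chains of a space $X$. Both complexes are \emph{augmented}:
$C_{-1}=\Z_2$, and the boundary of a point is $1$. Their homology is thus
reduced homology. In particular, $\tilde\beta_{-1}(X)$ equals $1$ if $X$ is
empty and $0$ otherwise, and $\tilde\beta_i(\emptyset)=0$ for $i\ge0$.
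Given sets $A_1,\dots,A_c$ and $\sigma\subseteq[c]$, we put
$A_\sigma=\bigcup_{a\in\sigma}A_a$.

\section{Homological almost-embeddings and Helly numbers}\label{s:hae}

\subsection{Non-embeddable complexes}

The \emph{support} of a singular chain is the union of the images of the
singular simplices that occur in it.

\begin{definition}[\cite{GPPTW}]
  A chain map $\gamma\colon C_*(K)\to C_*(\Rspace)$ is \emph{nontrivial} if
  it is the identity in degree $-1$, that is, if it sends each vertex to a
  sum of an odd number of points. A \emph{homological almost-embedding} of
  $K$ in $\Rspace$ is a nontrivial chain map that sends disjoint faces to
  chains with disjoint supports.
\end{definition}

Apart from basic homological algebra, the proofs use only the following
result.

\begin{theorem}[{\cite[Corollary~14]{GPPTW}}]\label{t:vkf}
  For every $d\ge0$, there is no homological almost-embedding of
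  $\Delta_{d+2}^{(\lceil d/2\rceil)}$ in $\R^d$.
\end{theorem}

\subsection{Constrained chain maps}

A \emph{monotone system} on $[n]$ is a collection
$X=(X_I)_{I\subseteq[n]}$ of subsets of a topological space $\Rspace$ such
that $X_I\subseteq X_J$ whenever $I\subseteq J$, and such that $X_I$ is
empty exactly when $I$ is. Let $K$ be a simplicial complex with vertex set
$[c]$. A chain map $\gamma\colon C_*(K)\to C_*(\Rspace)$ is
\emph{constrained by $X$} if there are pairwise disjoint nonempty sets
$A_1,\dots,A_c\subseteq[n]$ such that $\gamma(\sigma)$ is supported in
$X_{A_\sigma}$ for every nonempty face $\sigma$ of $K$.

\begin{proposition}\label{p:ccm}
  Let $K$ be a simplicial complex with vertex set $[c]$, where $c\ge2$. Let
  $b\ge0$ and $n=n(b,c)$. If a monotone system $X$ on $[n]$ satisfies
  $\tilde\beta_i(X_I)\le b$ for all $I\subseteq[n]$ and $0\le i<\dim K$,
  then some nontrivial chain map $C_*(K)\to C_*(\Rspace)$ is constrained by
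  $X$.
\end{proposition}

Both of our theorems follow from this proposition.

\begin{proof}[Proof of Theorem~\ref{t:main}]
  Let $K=\Delta_{d+2}^{(\lceil d/2\rceil)}$, so that $c=d+3$ and
  $n=n(b,c)=C_d(b+1)+1$. Suppose that $\F$ satisfies~\eqref{e:hyp} and has
  an inclusion-minimal subfamily $\{U_1,\dots,U_N\}$ with empty
  intersection, where $N\ge n$. For $I\subseteq[n]$ put
  $X_I=\bigcap_{i\in[N]\setminus I}U_i$, the intersection of no sets being
  $\R^d$. By minimality this is a monotone system, and by~\eqref{e:hyp}
  Proposition~\ref{p:ccm} applies to it. Let $\gamma$ and $A_1,\dots,A_c$
  be the resulting chain map and sets. If $\sigma$ and $\tau$ are disjoint
  faces, then $A_\sigma\cap A_\tau=\emptyset$, and so
  $X_{A_\sigma}\cap X_{A_\tau}=U_1\cap\dots\cap U_N=\emptyset$. Hence
  $\gamma$ is a homological almost-embedding, contrary to
  Theorem~\ref{t:vkf}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:radon}]
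  Let $p_1,\dots,p_n$ be $n=n(b,c)$ distinct points. Put
  $X_\emptyset=\emptyset$, and $X_I=\conv_\F\{p_i:i\in I\}$ for
  $I\neq\emptyset$. The chain map given by Proposition~\ref{p:ccm} is
  nontrivial but is not a homological almost-embedding. So there are
  disjoint nonempty faces $\sigma,\tau$ with
  $X_{A_\sigma}\cap X_{A_\tau}\ne\emptyset$, and $A_\sigma,A_\tau$ index
  the required subsets. The statement on $\R^d$ follows from
  Theorem~\ref{t:vkf}.
\end{proof}

\section{Constrained chain maps from a dimension count}\label{s:count}

\subsection{Labelled complexes}

\begin{definition}
  A \emph{labelled complex} on $[n]$ of length $c$ is a chain complex
  \[
    Q_c\xrightarrow{\ \partial\ }Q_{c-1}\xrightarrow{\ \partial\ }\cdots
    \xrightarrow{\ \partial\ }Q_0
  \]
  of finite-dimensional vector spaces with chosen bases, in which every
  basis element carries a subset of $[n]$, its \emph{label}. Write $Q_j[I]$
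  for the span of the basis elements of $Q_j$ with label contained in $I$.
  We require that all labels in $Q_0$ are empty, and that
  $\partial Q_j[I]\subseteq Q_{j-1}[I]$ for all $j\ge1$ and
  $I\subseteq[n]$.

  A vector $q\in Q_0$ is a \emph{root} if there are a partition of $[n]$
  into nonempty sets $A_1,\dots,A_c$ and vectors
  $f(\sigma)\in Q_{|\sigma|}[A_\sigma]$, for $\sigma\subseteq[c]$, such
  that
  \begin{equation}\label{e:root}
    f(\emptyset)=q\qquad\text{and}\qquad
    \partial f(\sigma)=\sum_{a\in\sigma}f(\sigma\setminus\{a\})
    \quad\text{for }\sigma\neq\emptyset .
  \end{equation}
\end{definition}

A root is thus the image of the empty face under a label-respecting chain
map from the simplex on $[c]$ to $Q$. Degrees are shifted by one: $Q_j$
corresponds to chains of dimension $j-1$.

\begin{lemma}\label{l:count}
  Let $K$ be a $k$-dimensional complex with vertex set $[c]$. Let $X$ be a
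  monotone system on $[n]$ with $\tilde\beta_i(X_I)\le b$ for all $I$ and
  $0\le i<k$. Suppose that there is a labelled complex $Q$ on $[n]$ of
  length $c$ such that $Q_0$ is spanned by roots and
  \begin{equation}\label{e:count}
    \dim Q_1[\emptyset]+b\sum_{j=2}^{k+1}\dim Q_j<\dim Q_0 .
  \end{equation}
  Then some nontrivial chain map $C_*(K)\to C_*(\Rspace)$ is constrained by
  $X$.
\end{lemma}

\begin{proof}
  For $0\le j\le k+1$, let $G_j$ be the vector space of tuples
  $(g_0,\dots,g_j)$ of linear maps $g_t\colon Q_t\to C_{t-1}(\Rspace)$ that
  satisfy
  \[
    \partial g_t=g_{t-1}\partial\quad(1\le t\le j),\qquad
    g_t(Q_t[I])\subseteq C_{t-1}(X_I)\quad(0\le t\le j,\ I\subseteq[n]).
  \]
  Let $V_j$ be the image of $G_j$ under the projection
  $(g_0,\dots,g_j)\mapsto g_0$. Since $C_{-1}(X_I)=\Z_2$ for every $I$, the
  space $V_0$ is the whole dual of $Q_0$.

  Let $j\ge1$, and choose a linear section $V_{j-1}\to G_{j-1}$ of the
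  projection, written
  $\varphi\mapsto(g^\varphi_0,\dots,g^\varphi_{j-1})$. Let $e$ be a basis
  element of $Q_j$, with label $\lambda(e)$. Then
  $\partial e\in Q_{j-1}[\lambda(e)]$, so $g_{j-1}^\varphi(\partial e)$
  belongs to $C_{j-2}(X_{\lambda(e)})$. This chain is a cycle: for $j=1$
  this is automatic, and for $j\ge2$ its boundary is
  $g^\varphi_{j-2}(\partial\partial e)=0$. Taking homology classes gives a
  linear map
  \[
    V_{j-1}\longrightarrow\bigoplus_e\tilde H_{j-2}(X_{\lambda(e)}),\qquad
    \varphi\longmapsto\bigl([g_{j-1}^\varphi(\partial e)]\bigr)_e .
  \]
  If $\varphi$ is in its kernel, then for each $e$ we can choose
  $g_j(e)\in C_{j-1}(X_{\lambda(e)})$ with boundary
  $g_{j-1}^\varphi(\partial e)$. As $X$ is monotone, this extends the tuple
  to an element of $G_j$, so $\varphi\in V_j$. Therefore
  \[
    \dim V_j\ge\dim V_{j-1}-\sum_e\tilde\beta_{j-2}(X_{\lambda(e)}).
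  \]
  For $j=1$ the sum counts the basis elements with empty label, so it
  equals $\dim Q_1[\emptyset]$. For $2\le j\le k+1$ it is at most
  $b\dim Q_j$. By~\eqref{e:count}, $V_{k+1}\ne0$.

  Take $(g_0,\dots,g_{k+1})\in G_{k+1}$ with $g_0\ne0$. Since roots span
  $Q_0$, some root $q$ has $g_0(q)=1$. Let $A_1,\dots,A_c$ and $f$ witness
  that $q$ is a root, and put $\gamma(\sigma)=g_{|\sigma|}(f(\sigma))$ for
  $\sigma\in K$. By~\eqref{e:root} this defines a chain map. It is
  nontrivial because $\gamma(\emptyset)=g_0(q)=1$, and $\gamma(\sigma)$ is
  supported in $X_{A_\sigma}$ because
  $f(\sigma)\in Q_{|\sigma|}[A_\sigma]$.
\end{proof}

\subsection{Choosing the block sizes}

The labelled complexes we need are provided by the next statement, which is
proved in Section~\ref{s:words}.

\begin{proposition}\label{p:test}
  Let $c\ge2$, let $1=m_1<m_2<\dots<m_c$ be integers, and put
  \[
    n=m_1+\dots+m_c,\qquad r=\frac{n!}{m_1!\cdots m_c!},\qquad
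    \omega_j=\prod_{a\in[c]\setminus\{j\}}\frac{m_a}{|m_a-m_j|}.
  \]
  There is a labelled complex $Q$ on $[n]$ of length $c$ such that
  \begin{enumerate}
  \item[\textup{(i)}] $Q_0$ has dimension $r$ and is spanned by roots;
  \item[\textup{(ii)}] $\dim Q_1[\emptyset]=r\sum_{a=2}^c 1/(m_a+1)$;
  \item[\textup{(iii)}] $\dim Q_j\le\omega_j\,r$ for $1\le j\le c$.
  \end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{p:ccm}]
  Let $k=\dim K$. By Lemma~\ref{l:count} and Proposition~\ref{p:test}, it
  suffices to find integers $1=m_1<\dots<m_c$ with sum $n$ such that
  \begin{equation}\label{e:sizes}
    \sum_{a=2}^c\frac1{m_a+1}+b\sum_{j=2}^{k+1}\omega_j<1 .
  \end{equation}
  Put $p=c-1$ and $L=4(b+1)$, and let $m_{u+1}=Lu^2$ for $u\in[p]$.
  Together with $m_1=1$, these numbers sum to $n(b,c)$. Fix $u\in[p]$. With
  $v$ ranging over $[p]\setminus\{u\}$, we have
  \[
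    \prod_v v^2=\frac{p!^2}{u^2},\qquad
    \prod_v|v-u|=(u-1)!\,(p-u)!,\qquad
    \prod_v(v+u)=\frac{(p+u)!}{2u\cdot u!}.
  \]
  Consequently
  \[
    \omega_{u+1}=\frac1{Lu^2-1}\prod_v\frac{v^2}{|v^2-u^2|}
    =\frac{2}{Lu^2-1}\cdot\frac{p!^2}{(p-u)!\,(p+u)!}\le\frac2{Lu^2-1}.
  \]
  Since $k\le p$, the left-hand side of~\eqref{e:sizes} is at most
  \[
    \sum_{u=1}^p\frac{2b+1}{Lu^2-1}
    \le\sum_{u=1}^p\frac{2}{4u^2-1}
    =\sum_{u=1}^p\Bigl(\frac1{2u-1}-\frac1{2u+1}\Bigr)<1 .\qedhere
  \]
\end{proof}

\begin{remark}
  We have not optimized the constants. In the plane, where $c=5$ and $k=1$,
  one may use the sizes $1,x,5x,5x+1,5x+2$ with $x=2b+3$. The first sum
  in~\eqref{e:sizes} is then less than $2/x<1/(b+1)$, and
  $\omega_2\le(5/4)^3/(2b+2)<1/(b+1)$. So~\eqref{e:sizes} holds, and we get
  $4b+4\le h(b,2)\le32b+51$.
\end{remark}

\section{A labelled complex of words}\label{s:words}

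It remains to prove Proposition~\ref{p:test}. We fix $m_1,\dots,m_c$, $n$
and $r$ as in its statement.

\subsection{The construction}

\paragraph{Words.}
A \emph{word} is a sequence $w=(w_1,\dots,w_n)$ whose entries are
\emph{letters} from $[c]$ or the \emph{star} $*$. A letter $a$ is
\emph{short} in $w$ if it occurs fewer than $m_a$ times, and \emph{full}
otherwise. For $0\le j\le c$, let $\Theta_j$ be the set of words in which
$1,\dots,j$ are short and $j+1,\dots,c$ are full. For $1\le j\le c$, let
\[
  \Omega_j=\Theta_{j-1}\sqcup\Theta_j
  =\{w:\text{all letters }a<j\text{ are short and all letters }a>j\text{ are full}\}.
\]
Membership in $\Omega_j$ depends only on how often the letters \emph{other
than $j$} occur. Because $n=m_1+\dots+m_c$, we also have the following two
facts.
\begin{itemize}
\item $\Theta_0$ consists of the $r$ star-free words in which every letter
  $a$ occurs exactly $m_a$ times.
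\item Every word in $\Theta_c$ has at least $c$ stars.
\end{itemize}

\paragraph{Definition of $Q$.}
Let $Q_0$ be the vector space with basis $\Theta_0$. For $1\le j\le c$, let
$Q_j$ be the vector space freely spanned by the star-free words of
$\Omega_j$. Define $\partial\colon Q_j\to Q_{j-1}$ by
\[
  \partial w=\begin{cases}w&\text{if }w\in\Theta_{j-1},\\
  0&\text{if }w\in\Theta_j.\end{cases}
\]
Then $\partial\partial=0$. For $j\ge1$ the labels will be attached to a
different basis of $Q_j$. To define and study it, we use the words that
contain stars.

\paragraph{Erasing letters.}
Let $\Sigma$ be one of the sets $\Theta_j$ or $\Omega_j$. For $i\in[n]$,
define a linear operator $\delta_i$ on the span of $\Sigma$ as follows. If
$w_i$ is a letter and replacing it by a star gives a word of $\Sigma$, then
$\delta_iw$ is that word. In all other cases $\delta_iw=0$. Clearly
$\delta_i^2=0$. The $\delta_i$ commute: if erasing two letters of
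$w\in\Sigma$ gives a word of $\Sigma$, then so does erasing either one.

For $I\subseteq[n]$, let $P_j[I]$ and $W_j[I]$ be the spans of the words of
$\Theta_j$ and of $\Omega_j$, respectively, that have no star at a position
in $I$. We grade them by the number of stars. With the differential
\[
  \delta=\sum_{i\in[n]\setminus I}\delta_i
\]
they are cochain complexes, since we work over $\Z_2$. A short letter stays
short when letters are erased. Hence, for $1\le j\le c$, inclusion and
projection give a short exact sequence of cochain complexes
\begin{equation}\label{e:ses}
  0\longrightarrow P_j[I]\longrightarrow W_j[I]\longrightarrow
  P_{j-1}[I]\longrightarrow0 .
\end{equation}
The degree-$0$ part of $W_j[I]$ is $Q_j$, and $P_0[I]$ is $Q_0$,
concentrated in degree $0$.

\paragraph{Writing the letter $j$.}
Fix $j\in[c]$. On the span of $\Omega_j$, let $\eta_i$ be the operator that
replaces a star at position $i$ by the letter $j$, and that sends words
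with a letter at position $i$ to $0$. Exchanging a star and the letter $j$
never affects membership in $\Omega_j$. So $\eta_i$ is well defined, it
commutes with $\delta_{i'}$ and $\eta_{i'}$ for $i'\ne i$, and
\begin{equation}\label{e:eta}
  \delta_i\eta_iw=w\qquad\text{whenever }w_i=* .
\end{equation}
Put $\rho_i=\eta_i\delta_i$. This operator overwrites a letter at position
$i$ by $j$, with result $0$ if the new word is not in $\Omega_j$. The
$\rho_i$ commute with each other. By~\eqref{e:eta} we have
$\delta_i\rho_i=\delta_i$, whence $\rho_i^2=\rho_i$ and
$\ker\rho_i=\ker\delta_i$.

\paragraph{Definition of the labels.}
The words of $\Theta_0$, with empty labels, form the chosen basis of $Q_0$.
For $j\ge1$ and a star-free word $w\in\Omega_j$, put
\[
  \lambda(w)=\{i\in[n]:w_i=j\},\qquad
  \hat w=\Bigl(\prod_{i\notin\lambda(w)}(\id+\rho_i)\Bigr)w\ \in Q_j .
\]
The vector $\hat w$ is $w$ plus a sum of words with more occurrences of
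$j$. So these vectors form a basis of $Q_j$. This is our chosen basis, and
the label of $\hat w$ is $\lambda(w)$.

\begin{lemma}\label{l:labels}
  For $1\le j\le c$ and $I\subseteq[n]$ we have
  \[
    Q_j[I]=\{x\in Q_j:\delta_ix=0\text{ for all }i\notin I\}=H^0(W_j[I]).
  \]
  Moreover, $Q$ is a labelled complex.
\end{lemma}

\begin{proof}
  If $i\notin\lambda(w)$, then $\rho_i\hat w=0$, because
  $\rho_i(\id+\rho_i)=0$. If $i\in\lambda(w)$, then every word occurring in
  $\hat w$ has the letter $j$ at position $i$, so $\rho_i\hat w=\hat w$.
  Hence the kernel of $\rho_i$ on $Q_j$, which is also the kernel of
  $\delta_i$, is spanned by the basis elements whose label avoids $i$. This
  proves the first equality. For $x\in Q_j$, every word in $\delta_ix$ has
  its only star at position $i$. So $\delta x=0$ if and only if
  $\delta_ix=0$ for all $i\notin I$, which is the second equality.

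  For $j\ge2$, the map $\partial\colon Q_j\to Q_{j-1}$ is the degree-$0$
  part of the composition of cochain maps
  $W_j[I]\to P_{j-1}[I]\to W_{j-1}[I]$ from~\eqref{e:ses}. It therefore
  sends $Q_j[I]$ into $Q_{j-1}[I]$. For $j=1$ there is nothing to check, as
  $Q_0[I]=Q_0$.
\end{proof}

\subsection{Exactness}

\begin{lemma}\label{l:W}
  We have $H^p(W_j[I])=0$ for all $p\ge1$, $1\le j\le c$ and
  $I\subseteq[n]$.
\end{lemma}

\begin{proof}
  For $i\notin I$, consider the cochain map
  \[
    \pi_i=\id+\delta\eta_i+\eta_i\delta=\id+\delta_i\eta_i+\eta_i\delta_i
  \]
  of $W_j[I]$. It is homotopic to the identity. If $w_i=*$, then $\pi_iw=0$
  by~\eqref{e:eta}. Otherwise $\pi_iw=w+\rho_iw$, a sum of words with the
  same starred positions as $w$. The composition of all $\pi_i$ with
  $i\notin I$ thus annihilates every word of $W_j[I]$ that contains a star.
  So the identity is homotopic to a map that vanishes in positive degrees.
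\end{proof}

\begin{lemma}\label{l:exact}
  Let $1\le j\le c-1$ and $I\subseteq[n]$. Every $x\in Q_j[I]$ with
  $\partial x=0$ lies in $\partial Q_{j+1}[I]$.
\end{lemma}

\begin{proof}
  Since $\partial x=0$, the vector $x$ is a sum of words of $\Theta_j$. By
  Lemma~\ref{l:labels}, $\delta x=0$. So $x\in H^0(P_j[I])$. The long exact
  sequence of~\eqref{e:ses}, with $j+1$ in place of $j$, contains
  \[
    Q_{j+1}[I]=H^0(W_{j+1}[I])\xrightarrow{\ \partial\ }H^0(P_j[I])
    \longrightarrow H^1(P_{j+1}[I]),
  \]
  and it suffices to show that the last group vanishes. By
  Lemma~\ref{l:W}, the long exact sequences also give
  $H^p(P_{t-1}[I])\cong H^{p+1}(P_t[I])$ for $p\ge1$ and $1\le t\le c$.
  Hence
  \[
    H^1(P_{j+1}[I])\cong H^2(P_{j+2}[I])\cong\dots\cong H^{c-j}(P_c[I]).
  \]
  Every word of $\Theta_c$ has at least $c$ stars, so $P_c[I]$ is zero in
  degree $c-j$.
\end{proof}

\subsection{Roots}

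\begin{proof}[Proof of Proposition~\ref{p:test}\,\textup{(i)}]
  We know that $\dim Q_0=|\Theta_0|=r$. We show that each $w\in\Theta_0$ is
  a root, for the partition given by $A_a=\{i:w_i=a\}$. Put
  $f(\emptyset)=w$.

  Fix $a\in[c]$. For $S\subseteq[n]\setminus A_a$, let $w^S$ be obtained
  from $w$ by writing the letter $a$ at all positions in $S$. Define
  \[
    f(\{a\})=\sum_{S\subseteq[n]\setminus A_a,\ w^S\in\Omega_1}w^S\ \in Q_1 .
  \]
  If $S\ne\emptyset$, then $a$ occurs more than $m_a$ times in $w^S$, so
  $w^S\notin\Theta_0$. Thus $\partial f(\{a\})=w$.

  To see that $f(\{a\})\in Q_1[A_a]$, fix $i\notin A_a$ and pair each set
  $S$ that avoids $i$ with $S\cup\{i\}$. Putting a star at position $i$
  turns $w^S$ and $w^{S\cup\{i\}}$ into the same word $w'$. If
  $w'\notin\Omega_1$, neither of them contributes to $\delta_if(\{a\})$. If
  $w'\in\Omega_1$, then both are in $\Omega_1$, because $\Omega_1$ is
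  defined by lower bounds on the numbers of occurrences only; their
  contributions then cancel. So $\delta_if(\{a\})=0$, and
  Lemma~\ref{l:labels} gives $f(\{a\})\in Q_1[A_a]$.

  Now let $2\le|\sigma|\le c$, and suppose that $f$ has been defined, as
  required, on all smaller sets. The vector
  $x=\sum_{a\in\sigma}f(\sigma\setminus\{a\})$ lies in
  $Q_{|\sigma|-1}[A_\sigma]$. It satisfies $\partial x=0$, since each term
  $f(\sigma\setminus\{a,a'\})$ appears twice in $\partial x$. By
  Lemma~\ref{l:exact}, we can choose $f(\sigma)\in Q_{|\sigma|}[A_\sigma]$
  with $\partial f(\sigma)=x$.
\end{proof}

\subsection{Counting words}

For nonnegative integers $u_1,\dots,u_c$ with sum $n$, the number of
star-free words in which each letter $a$ occurs $u_a$ times is
\begin{equation}\label{e:multi}
  \frac{n!}{u_1!\cdots u_c!}=r\prod_{a=1}^c\frac{m_a!}{u_a!}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:test}\,\textup{(ii)}]
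  The basis elements of $Q_1$ with empty label correspond to the star-free
  words that avoid the letter $1$ and in which all other letters are full.
  Since $m_2+\dots+m_c=n-1$, exactly one letter $a\ge2$ occurs $m_a+1$
  times in such a word, and every other letter $a'\ge2$ occurs $m_{a'}$
  times. By~\eqref{e:multi}, there are $r/(m_a+1)$ such words for each $a$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:test}\,\textup{(iii)}]
  For integers $m\ge1$ and $u\ge0$ we have $m!/u!\le m^{m-u}$. Indeed, for
  $u\le m$ the left-hand side is a product of $m-u$ factors that are at
  most $m$, and for $u>m$ it is the inverse of a product of $u-m$ factors
  greater than $m$. As $\sum_a(m_a-u_a)=0$, the number~\eqref{e:multi} is
  therefore at most
  \[
    r\prod_{a=1}^c m_a^{\,m_a-u_a}
    =r\prod_{a\ne j}\Bigl(\frac{m_a}{m_j}\Bigr)^{m_a-u_a}.
  \]
  For a star-free word of $\Omega_j$ we have $m_a-u_a\ge1$ if $a<j$ and
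  $u_a-m_a\ge0$ if $a>j$, and $u_j$ is determined by the other $u_a$.
  Summing over all possibilities, we obtain
  \[
    \dim Q_j\le r\prod_{a<j}\Bigl(\sum_{t\ge1}\Bigl(\frac{m_a}{m_j}\Bigr)^t\Bigr)
    \prod_{a>j}\Bigl(\sum_{t\ge0}\Bigl(\frac{m_j}{m_a}\Bigr)^t\Bigr)
    =r\prod_{a<j}\frac{m_a}{m_j-m_a}\prod_{a>j}\frac{m_a}{m_a-m_j}
    =\omega_j\,r .\qedhere
  \]
\end{proof}

This completes the proof of Proposition~\ref{p:test}, and with it the
proofs of Proposition~\ref{p:ccm} and of Theorems~\ref{t:main}
and~\ref{t:radon}.

\end{document}
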